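\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfh{{\mathbf h}}\def\bfa{{\mathbf a}}\def\bfx{{\mathbf x}}
\def\bfY{{\mathbf Y}}\def\bfZ{{\mathbf Z}}
\def\alp{\alpha}\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\E{{\mathbb E}}
\def\cH{{\mathcal H}}\def\cE{{\mathcal E}}\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}\def\cY{{\mathcal Y}}
\def\grM{{\mathfrak M}}\def\grm{{\mathfrak m}}\def\grK{{\mathfrak K}}
\def\grS{{\mathfrak S}}\def\grJ{{\mathfrak J}}\def\grg{{\mathfrak g}}
\def\grt{{\mathfrak t}}\def\grc{{\mathfrak c}}\def\grn{{\mathfrak n}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}\def\re{\operatorname{Re}}
\def\avg{\operatorname*{avg}}

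\begin{document}
\title[Below the convexity barrier]{The inhomogeneous cubic Vinogradov system\\ below the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We establish the expected asymptotic formula for the number of integral solutions of
\[
\sum_{i=1}^5(x_i^j-y_i^j)=h_j\quad(1\le j\le3),
\]
with $1\le x_i,y_i\le X$, when $h_1=0$ and $0<|h_2|\le X^{1/2}$. Earlier work required twelve variables in place of ten. The minor arcs are shown to contribute $o(X^4)$, whereas square-root cancellation would give $X^5$. When $h_1\ne0$, we extend Wooley's asymptotic formula for the associated $2s$-th moment from $s\ge6$ to all real $s>11/2$.
\end{abstract}
\maketitle

\section{Introduction}
For a Diophantine system of total degree $D$ in $n$ variables of size $X$, the circle method predicts a main term of order $X^{n-D}$. An estimate for the minor arcs based on absolute values cannot be expected to improve on $X^{n/2}$, and so the method meets a barrier at $n=2D$. Few non-quadratic problems have been settled at or below this barrier (see \cite{BW2014,BW2019} for examples). Wooley \cite{Woo2023a} reached it for the inhomogeneous cubic Vinogradov system. In this paper we pass below it.

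Write $e(z)=e^{2\pi iz}$ and $\psi(x;\bfalp)=\alp_1x+\alp_2x^2+\alp_3x^3$. For $s>0$ and $\bfh\in\Z^3$, put
\[
B_s(X;\bfh)=\int_{[0,1)^3}\Bigl|\sum_{1\le x\le X}e(\psi(x;\bfalp))\Bigr|^{2s}e(-\bfalp\cdot\bfh)\d\bfalp .
\]
When $s$ is an integer, this is the number of solutions of
\begin{equation}\label{1.1}
\sum_{i=1}^s(x_i^j-y_i^j)=h_j\quad(1\le j\le3)
\end{equation}
with $1\le x_i,y_i\le X$. Let $I(\bfbet)=\int_0^1e(\psi(u;\bfbet))\d u$ and $S(q,\bfa)=\sum_{r=1}^qe(\psi(r;\bfa/q))$. The singular integral and series are
\begin{align}
\grJ_s(\bfh)&=\int_{\R^3}|I(\bfbet)|^{2s}e\Bigl(-\sum_{j=1}^3\beta_jh_jX^{-j}\Bigr)\d\bfbet,\label{1.2}\\
\grS_s(\bfh)&=\sum_{q=1}^\infty\sum_{\substack{1\le\bfa\le q\\(q,a_1,a_2,a_3)=1}}|q^{-1}S(q,\bfa)|^{2s}e(-\bfa\cdot\bfh/q).\label{1.3}
\end{align}
Both converge absolutely for $s>4$ (see \cite[Theorems 1.3 and 2.4]{AKC2004}). Wooley \cite[Theorems 1.1 and 1.2]{Woo2023a} proved that
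\begin{equation}\label{1.4}
B_s(X;\bfh)=\grJ_s(\bfh)\grS_s(\bfh)X^{2s-6}+o(X^{2s-6})
\end{equation}
for integers $s\ge6$, both when $h_1\ne0$, and when $h_2\ne0$ and $X$ is large in terms of $h_2$. The barrier lies at $s=6$. We lower the threshold in both cases.

\begin{theorem}\label{theorem1.1}
Suppose that $h_1=0$ and $0<|h_2|\le X^{1/2}$. Then, uniformly in $h_2$ and $h_3$, one has
\[
B_5(X;\bfh)=\grJ_5(\bfh)\grS_5(\bfh)X^4+o(X^4).
\]
In particular, let $\bfh=(0,h_2,h_3)$ be fixed, with $h_2\ne0$. If $2\mid h_2$ and $6\mid h_3$, then $B_5(X;\bfh)\sim C(\bfh)X^4$ with $C(\bfh)>0$, and otherwise $B_5(X;\bfh)=0$.
\end{theorem}

\begin{theorem}\label{theorem1.2}
Let $s>11/2$ be real. There is a number $c=c(s)>0$ such that, uniformly for $\bfh\in\Z^3$ with $0<|h_1|\le sX$, one has
\[
B_s(X;\bfh)=\grJ_s(\bfh)\grS_s(\bfh)X^{2s-6}+O(X^{2s-6-c}).
\]
\end{theorem}

The upper bound on $|h_1|$ is no restriction for integral $s$, since beyond it both $B_s(X;\bfh)$ and $\grJ_s(\bfh)$ vanish. Note also that $s=5$ is the least integer for which \eqref{1.3} converges absolutely.

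As far as we know, only upper bounds were available for $s<6$. Brandes and Hughes \cite{BH2022} showed that $B_s(X;\bfh)=o(X^s)$ when $s\le5$ and $(h_1,h_2)\ne(0,0)$. Wooley \cite{Woo2023b} obtained $B_5(X;\bfh)\ll X^{9/2+\eps}$ for $h_1\ne0$, and $B_5(X;\bfh)\ll X^{14/3+\eps}$ for $h_2\ne0$. Brandes and Wooley \cite{BrW2026} have recently given essentially sharp bounds for $s\le3$. When $h_1=0$ and $h_2\ne0$ is fixed, the small cap estimate of Demeter, Guth and Wang \cite{DGW2020}, used as in \cite[\S8]{Woo2023a}, leads to $B_5(X;\bfh)\ll X^{4+\eps}$.

One would like an asymptotic formula for $B_5(X;\bfh)$ for every $\bfh$, and we fall short of this. Our methods do not reach $s=5$ when $h_1\ne0$, where the triples $h_j=a^j-b^j$ carry $\gg X^4$ trivial solutions. Nor do they treat $h_1=h_2=0$, even for $s=6$. The proof of Theorem \ref{theorem1.1} gives no rate of convergence.

We begin in \S2 from the shifting argument of \cite{Woo2012,Woo2023a}. When $h_1=0$, this confines $\alp_3$ to a set of measure about $1/X$. Square-root cancellation on that set, which we establish without any loss in \S3, gives a minor arc bound of exactly the order of the main term. The remaining cancellation comes from a limit law. We show that on this set the normalised Weyl sum is asymptotically Gaussian, so that its tenth moment in $\alp_1$ is asymptotically constant, and hence orthogonal to $e(h_2\alp_2)$.

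The limit law cannot be read off from known moments. We deduce it from a rigidity theorem for stationary processes, proved in \S\S4 to 7. The first theorem in which ergodicity and a spectral condition force a process to be Gaussian is due to Foia\c s and Str\u atil\u a \cite{FS1968}. Our proof borrows the study of slowly diverging orbits from Ratner \cite{Rat1983}, an averaging argument from \cite{GLPS1988}, and the commutator argument of Bieberbach, Zassenhaus and Auslander (see \cite[Chapter VIII]{Rag1972}). It must use the cubic term, since quadratic Weyl sums are not asymptotically Gaussian \cite{Mar1999}. The minor arcs are estimated in \S8, and the major arcs in \S9.

Statements involving $\eps$ hold for every $\eps>0$, with implicit constants that may depend on $\eps$ and $s$. For real $\theta$, we write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $\avg$ denotes a mean value.

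\section{Two estimates via shifts}
A \emph{weight} is a function $w$ of bounded variation supported in $[-3,3]$. Implicit constants may depend on its total variation. Put $f_w(\bfalp)=\sum_xw(x/X)e(\psi(x;\bfalp))$, and define
\[
\Phi_s(\alp_3;w)=\int_{[0,1)^2}|f_w(\bfalp)|^{2s}e(-\bfalp\cdot\bfh)\d\alp_1\d\alp_2 .
\]
Let $U_s(\alp_3;w)$ be the same integral without the factor $e(-\bfalp\cdot\bfh)$. Write $w_y(u)=w(u-y/X)$. For $y\in\Z$ one has
\[
|f_{w_y}(\bfalp)|=|f_w(\alp_1+2y\alp_2+3y^2\alp_3,\alp_2+3y\alp_3,\alp_3)|.
\]
Hence, with $\nu(y)=2h_1y\alp_2+(3h_2y+3h_1y^2)\alp_3$, a change of variables gives
\begin{equation}\label{2.1}
\Phi_s(\alp_3;w)=\int_{[0,1)^2}|f_{w_y}(\bfalp)|^{2s}e(-\bfalp\cdot\bfh-\nu(y))\d\alp_1\d\alp_2 .
\end{equation}

\begin{lemma}\label{lemma2.1}
Suppose that $h_1=0$, and that $w$ is smooth and supported in $[-2,2]$. Then for each natural number $r$ one has
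\[
\Phi_5(\alp_3;w)\ll_r(X\|3h_2\alp_3\|)^{-r}\sum_{j=0}^r\int_0^rU_5(\alp_3;w^{(j)}_y)\d y .
\]
\end{lemma}

\begin{proof}
By \eqref{2.1}, the $r$-th forward difference of $y\mapsto\Phi_5(\alp_3;w_y)$ at $0$ equals $(e(3h_2\alp_3)-1)^r\Phi_5(\alp_3;w)$. It is bounded by the integral over $[0,r]$ of the modulus of the $r$-th derivative. Each differentiation produces a factor $X^{-1}$, and H\"older's inequality completes the proof.
\end{proof}

The next lemma is a version of \cite[Lemma 2.1]{Woo2023a} for fractional moments. Put
\[
g(\alp_3)=\sup_{\theta}\Bigl|\sum_{1\le y\le X}e(3h_1\alp_3y^2+\theta y)\Bigr| .
\]

\begin{lemma}\label{lemma2.2}
For real $s\ge1$ one has $\Phi_s(\alp_3;1_{(0,1]})\ll X^{\eps-1}g(\alp_3)U_s(\alp_3;1_{(0,2]})$.
\end{lemma}

\begin{proof}
Let $w=1_{(0,1]}$ and $Y=\lfloor X\rfloor$, and regard $a_y=|f_{w_y}(\bfalp)|^{2s}$ $(1\le y\le Y)$ as a function on $\Z/Y\Z$. Then $|\sum_ya_ye(-\nu(y))|\le g(\alp_3)\|\widehat a\|_1$, where $\|\widehat a\|_1$ is the sum of the moduli of its Fourier coefficients. Cauchy's inequality and Parseval's identity on dyadic ranges of frequencies give Bernstein's estimate
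\[
\|\widehat a\|_1\ll\max_ya_y+\sum_{u=2^j\le Y}\Bigl(u^{-1}\sum_{y\bmod Y}|a_{y+u}-a_y|^2\Bigr)^{1/2}.
\]
Write $F(\theta)=|f_{1_{(0,2]}}(\alp_1+\theta,\alp_2,\alp_3)|$, and let $\phi_u(\theta)=u^{-1}|\sum_{x=1}^ue(x\theta)|^2$ be the Fej\'er kernel. The sum of $e(\psi(x;\bfalp))$ over any subinterval of $[1,2X]$ is $O(F^*)$, where $F^*=\int_0^1\min\{X,\|\theta\|^{-1}\}F(\theta)\d\theta$. For all but $u$ values of $y$, the sums defining $a_{y+u}$ and $a_y$ differ by two sums of length $u$. Thus, by Parseval's identity,
\[
u^{-1}\sum_{y\bmod Y}|a_{y+u}-a_y|^2\ll(F^*)^{4s}+(F^*)^{4s-2}\int_0^1\phi_u(\theta)F(\theta)^2\d\theta .
\]
Now average \eqref{2.1} over $y$, and apply the inequalities of H\"older and Minkowski.
\end{proof}

\section{Auxiliary mean value estimates}
Let $\grM(Q)$ be the union of the arcs $|q\alp-a|\le QX^{-3}$ in $\R/\Z$ with $1\le q\le Q$ and $(a,q)=1$, and let $\grm(Q)$ be its complement. Let $\grK(Z)$ be the union of the boxes $|q\alp_j-a_j|\le ZX^{-j}$ $(1\le j\le3)$ with $1\le q\le Z$ and $(q,a_1,a_2,a_3)=1$.

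A theorem of Baker \cite[Theorem 5.1]{Bak1986} (see also \cite[\S2.3]{BCS}) states that if a cubic Weyl sum of length $N$ has modulus at least $A\ge N^{3/4+\eps}$, then $q\ll(N/A)^3N^\eps$ and $|q\alp_j-a_j|\ll(N/A)^3N^{\eps-j}$ for some $q$ and $\bfa$. By partial summation,
\begin{equation}\label{3.1}
f_w(\bfalp)\ll X^{1+\eps}Z^{-1/3}\quad(\bfalp\notin\grK(Z),\ 1\le Z\le X^{3/4}).
\end{equation}
Put $\Psi(\alp)=(q+X^3|q\alp-a|)^{-1}$ on the arcs of $\grM(X^{3/4})$, and $\Psi(\alp)=0$ elsewhere. The integral of $\Psi$ over the arcs with a given $q$ is $O(X^{\eps-3})$. The quadratic case of Vinogradov's mean value theorem and \eqref{3.1} give
\begin{equation}\label{3.2}
U_3(\alp_3;w)\ll X^{3+\eps},\qquad U_5(\alp_3;w)\ll X^{6+\eps}+X^{7+\eps}\Psi(\alp_3)^{4/3}.
\end{equation}
The cubic case \cite{Woo2016} gives $\int_0^1U_s(\alp_3;w)\d\alp_3\ll X^{s+\eps}$ for $s=5,6$.

\begin{lemma}\label{lemma3.1}
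When $0<|h_1|\ll X$, one has $\int_0^1g(\alp)^2U_5(\alp;1_{(0,2]})\d\alp\ll X^{6+\eps}$.
\end{lemma}

\begin{proof}
Write $U_5(\alp;1_{(0,2]})=\sum_lb_le(l\alp)$, so that $b_l\ge0$ and $b_0\ll X^{5+\eps}$. Weyl differencing gives $g(\alp)^2\ll X+\sum_{t\le X}\min\{X,\|6h_1t\alp\|^{-1}\}$. Majorise each minimum by a sum of the Fej\'er kernels $\phi_u$ with $u=2^j\le2X$. By the divisor bound, the integral in question is then
\[
\ll X^\eps\Bigl(Xb_0+\sum_{|l|\le2X^2}b_{6h_1l}\Bigr)\ll X^{6+\eps}+X^\eps\int_0^1\phi_v(6h_1\alp)U_5(\alp;1_{(0,2]})\d\alp,
\]
where $v=\lceil4X^2\rceil$. Insert \eqref{3.2}. The first term there contributes $O(X^{6+\eps})$. For the second, note that $\phi_v(6h_1\alp)\ll1$ on the arcs with $q\nmid6h_1$, since on them $\|6h_1\alp\|\ge1/(2q)$. For the remaining $O(X^\eps)$ values of $q$ use $\phi_v\ll X^2$. Hence $\int_0^1\phi_v(6h_1\alp)\Psi(\alp)\d\alp\ll X^{\eps-1}$, and the lemma follows.
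\end{proof}

We turn to mean values over $D=[0,1)^2\times I$, where $I$ is an interval of length $\delta\le1$. Let $H$ and $K$ be powers of $2$ with $8X<KH\le16X$ and $H\ge\delta^{-1/3}$. Cover $[-3X,3X]$ by $K$ consecutive intervals $\theta$ of length $H$, and let $f_\theta$ be the part of $f_w$ with $x\in\theta$. We discard those $\theta$ for which $f_\theta$ is identically zero. With $k(t)=\pi^{-1}H(1+H^2t^2)^{-1}$, put
\begin{align}
m_\theta(\bfalp)&=\int_\R|f_\theta(\alp_1+t,\alp_2,\alp_3)|^2k(t)\d t\notag\\
&=\sum_{x,y\in\theta}w(x/X)\overline{w(y/X)}e^{-2\pi|x-y|/H}e(\psi(x;\bfalp)-\psi(y;\bfalp)).\label{3.3}
\end{align}
The following is a variant of the refined decoupling inequalities of \cite{GIOW2020} and \cite{CLPY}.

\begin{lemma}\label{lemma3.2}
For $\rho=1$ and $\rho=3/5$ one has
\[
\int_D|f_w|^{12}\Bigl(\sum_\theta m_\theta^\rho\Bigr)^{-5}\d\bfalp\ll
\begin{cases}\delta K^\eps X&(\rho=1),\\ \delta X^\eps KH^3&(\rho=3/5).\end{cases}
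\]
\end{lemma}

\begin{proof}
Suppose that $L\ge1$ and that the $j$-th derivative of $\psi(x;\bfbet)$ is $O(LH^{-j})$ on $\theta$ for $1\le j\le3$. The product of $e(\psi(x;\bfbet))$ with a smooth cutoff equal to $1$ on $\theta$ has Fourier transform $O(L^2k)$. Since $k*k\ll k$, it follows that
\begin{equation}\label{3.4}
|f_\theta(\bfalp+\bfbet)|^2+m_\theta(\bfalp+\bfbet)\ll L^4m_\theta(\bfalp).
\end{equation}
For an interval $\tau$ that is a union of intervals $\theta$, put $G_\tau=\sum_{\theta\subseteq\tau}m_\theta^\rho$ and
\[
J_\tau=\int_{[0,1)^2\times\R}|f_\tau|^{12}G_\tau^{-5}W\d\bfalp,\qquad W=(1+\operatorname{dist}(\alp_3,I)/\delta)^{-2}.
\]
Let $K_0$ be a large power of $2$. Suppose that $\tau$ has left endpoint $x_0$ and length $H_1\ge K_0^3H$, and divide it into $K_0$ equal intervals $\tau'$. For $\mathbf b\in\R^3$, define $\bfbet$ by
\[
\psi(x;\bfbet)=\text{constant}+K_0^3\sum_{j=1}^3b_j((x-x_0)/H_1)^j,
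\]
and put $A_\tau=\int_{\R^3}|f_\tau(\bfalp+\bfbet)|^{12}(1+|\mathbf b|)^{-300}\d\mathbf b$. The decoupling theorem \cite[Theorem 1.2]{BDG2016} is the first of the inequalities
\[
A_\tau\ll K_0^\eps\Bigl(\sum_{\tau'}A_{\tau'}^{1/6}\Bigr)^6\le K_0^\eps G_\tau(\bfalp)^5\sum_{\tau'}A_{\tau'}G_{\tau'}(\bfalp)^{-5},
\]
and the second is H\"older's. By \eqref{3.4}, replacing $\bfalp$ by $\bfalp+\bfbet$ alters $G_\tau$ and $G_{\tau'}$ by factors $O((1+|\mathbf b|)^4)$. It alters $W$ by a factor $O((1+|\mathbf b|)^2)$, since $|\beta_3|\le|\mathbf b|\delta$. Multiplying by $WG_\tau^{-5}$ and integrating, we obtain $J_\tau\ll K_0^\eps\sum_{\tau'}J_{\tau'}$, with a constant independent of $K_0$.

Iterate, and use the triangle inequality once the length is below $K_0^3H$. When $K_0$ is large in terms of $\eps$, the integral in the lemma is therefore $O(K^\eps\sum_\theta J_\theta)$. Finally, $J_\theta\ll\int|f_\theta|^{12-10\rho}W\d\bfalp$ by \eqref{3.4}. This is $O(\delta H)$ when $\rho=1$, and $O(\delta H^{3+\eps})$ when $\rho=3/5$.
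\end{proof}

\begin{lemma}\label{lemma3.3}
Suppose that $(a,q)=1$, $q\le X$ and $\delta\ge X^{-3}$, and that $|\alp_3-a/q|\asymp\delta$ throughout $I$. Put
\[
\Delta=1+X^{-1}\delta^{-2/3}+q^{-1}X^{-2}\delta^{-4/3}+q\delta^{1/3}.
\]
Then $\int_IU_5(\alp_3;w)\d\alp_3\ll\delta X^{5+\eps}\Delta$. If in addition
\begin{equation}\label{3.5}
\delta\ge X^{-2}\quad\text{and}\quad\Delta\le X^{1/60},
\end{equation}
then for every $N\ge1$ one has
\begin{equation}\label{3.6}
\operatorname{mes}\{\bfalp\in D:|f_w(\bfalp)|^2>NX\}\ll\delta N^{-11/2},
\end{equation}
and in particular $\int_IU_5(\alp_3;w)\d\alp_3\ll\delta X^5$.
\end{lemma}

\begin{proof}
Take $H\asymp\delta^{-1/3}$, and write $G=\sum_\theta m_\theta$. In \eqref{3.3} put $x=y+t$. The condition that $y$ and $y+t$ lie in the same $\theta$ restricts $y$ to an interval modulo $H$, and is removed by completion. After partial summation we find that
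\[
G\ll X+X^\eps\sum_{1\le t\le H}\sup_{J,\beta}\Bigl|\sum_{y\in J}e(3t\alp_3y^2+\beta y)\Bigr|,
\]
where $J$ runs over subintervals of $[-3X,3X]$. Apply Cauchy's inequality, Weyl differencing, and \cite[Lemma 2.2]{Vau1997} with the usual transference principle (as in \cite[Lemma 3.2]{Woo2023a}). With $\lambda=q+HX^2|q\alp_3-a|\asymp qHX^2\delta$, this gives
\begin{align*}
G^2&\ll X^2+X^\eps H\Bigl(HX+\sum_{l\le36HX}\min\{X,\|l\alp_3\|^{-1}\}\Bigr)\\
&\ll X^2+X^\eps H(HX+HX^2/\lambda+\lambda)\ll X^{2+\eps}\Delta
\end{align*}
on $D$. Since $(\sum m_\theta^{3/5})^5\le K^2G^3$, Lemma \ref{lemma3.2} shows that
\begin{equation}\label{3.7}
\int_D|f_w|^{12}\d\bfalp\ll\delta X^{6+\eps}\Delta^{3/2}.
\end{equation}
The first conclusion follows from \eqref{3.2}, as $U_5\le U_6^{2/3}U_3^{1/3}$.

Assume \eqref{3.5}. When $N>X^{1/18}$, the bound \eqref{3.6} follows from \eqref{3.7}. Otherwise, choose instead $H\asymp XN^{-6}$ with $H\ge X^{2/3}$. By \eqref{3.3} and orthogonality in $\alp_1$ and $\alp_2$, the function $G$ has mean $O(X)$ and variance $O(KH^2)$. Thus $G\ll X$ outside a subset of $D$ of measure $O(\delta N^{-6})$. On the rest of $D$, Lemma \ref{lemma3.2} with $\rho=1$ bounds the integral of $|f_w|^{12}$ by $O(\delta N^\eps X^6)$. This proves \eqref{3.6}.
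\end{proof}

\section{Stationary waves}
The notation of \S\S4 to 7 is independent of that used elsewhere. Let $A$ be the additive group of real polynomials in $\xi$ of degree at most $3$. A \emph{system} is a measure-preserving action $(T_P)_{P\in A}$ on a standard probability space $(\Omega,\mu)$, and we write $T_PY=Y\circ T_P$. A \emph{wave} is a function $Y\in L^2(\mu)$ such that
\[
\langle T_PY,Y\rangle=\int_{-3}^3e(P(\xi))\rho_Y(\xi)\d\xi\quad(P\in A)
\]
for some integrable \emph{density} $\rho_Y\ge0$. The waves form a closed subspace $\cH$ of $L^2(\mu)$. By the spectral theorem there is a bounded self-adjoint operator on $\cH$, also denoted by $\xi$, with $T_P=e(P(\xi))$. It has no eigenvalues. For an interval $\theta$ we put $Y_\theta=1_\theta(\xi)Y$. The spectrum of $Y_\theta$ lies in the closure of $\gamma(\theta)$, where $\gamma(\xi)=(1,\xi,\xi^2,\xi^3)$. The constant polynomials show that the law of a wave is invariant under rotation.

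\begin{theorem}\label{theorem4.1}
In an ergodic system, every wave is a complex Gaussian variable.
\end{theorem}

We begin with the fourth moment.

\begin{lemma}\label{lemma4.2}
In an ergodic system, waves lie in $L^4(\mu)$, and
\[
\E[Y_1Y_2\overline{Y_3Y_4}]=\langle Y_1,Y_3\rangle\langle Y_2,Y_4\rangle+\langle Y_1,Y_4\rangle\langle Y_2,Y_3\rangle .
\]
\end{lemma}

\begin{proof}
Let $\theta$ run over the dyadic intervals of length $1/n$. The spectrum of $Y_\theta$ has diameter $O(1/n)$, so Sobolev's inequality gives
\begin{equation}\label{4.1}
\E\sup_P(1+|P|/n)^{-5}\sum_\theta|Y_\theta(T_P\omega)|^2\ll\|Y\|^2 .
\end{equation}
Suppose first that $Y$ and $Y'$ are unit waves carried by intervals of length $\ell$, at distance between $\ell$ and $2\ell$. We claim that $\|YY'\|_2\ll1$. After an affine change of $\xi$, we may suppose that $\ell=1$ and that both intervals lie in $[0,4]$. Let $\varphi$ be a positive Schwartz function with compactly supported Fourier transform. The functions $\varphi(P/n)(Y_\theta Y'_{\theta'})(T_P\omega)$ of $P$ have Fourier supports within $O(1/n)$ of $\gamma(\theta)+\gamma(\theta')$, and these sets have bounded overlap. By \eqref{4.1}, therefore, the mean of $|YY'|^2(T_P\omega)$ over $|P|\le n$ is $O(1)$ with probability at least $1/2$. The claim follows from the ergodic theorem on letting $n\to\infty$.

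For any unit wave, a Whitney decomposition gives $Y^2=S+O(\sum_\theta|Y_\theta|^2)$, where $S$ is a sum of products $Y_IY_{I'}$ of the kind just considered. Their spectra have bounded overlap, since $\gamma(\xi)+\gamma(\xi')$ determines $\{\xi,\xi'\}$. Hence $\|S\|_2\ll1$. The same appeal to \eqref{4.1} and the ergodic theorem now gives $\|Y\|_4\ll1$.

Write $\theta\approx\theta'$ when the intervals are equal or adjacent, and put $S_{ij}=\sum_{\theta\approx\theta'}Y_{i,\theta}\overline{Y_{j,\theta'}}$. Comparison of spectra shows that
\[
\E[Y_1Y_2\overline{Y_3Y_4}]=\E[S_{13}S_{24}]+\E[S_{14}S_{23}]+O\Bigl(\sum_{i,\theta}\|Y_{i,\theta}\|^4\Bigr).
\]
The summands of $S_{ij}$ have spectra of bounded overlap away from $0$, and by ergodicity their spectral mass at $0$ comes from their means. Thus $S_{ij}$ has mean $\langle Y_i,Y_j\rangle$ and variance $O(\sum_{l,\theta}\|Y_{l,\theta}\|^4)$. This sum tends to $0$ as $n\to\infty$.
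\end{proof}

In particular, for waves with bounded densities, Bessel's inequality gives
\begin{equation}\label{4.2}
\operatorname{Var}\Bigl(r^{-1}\sum_{t=1}^rT_{t\xi}(Y\overline{Y'})\Bigr)\ll r^{-1}\|\rho_Y\|_\infty\|\rho_{Y'}\|_\infty .
\end{equation}

\begin{lemma}\label{lemma4.3}
Let $F_j$ be random functions on $A$ whose finite-dimensional laws are asymptotically invariant under translation. Suppose that their joint moments of orders $2$ and $4$ converge to those of the circular Gaussian process with covariance $\int_{-3}^3e(P(\xi)-P'(\xi))\rho(\xi)\d\xi$, where $\rho$ is bounded. Then a subsequence converges in finite-dimensional law to a mixture of processes $(T_PY)_{P\in A}$, in each of which $Y$ is a wave of density $\rho$ in an ergodic system.
\end{lemma}

\begin{proof}
A subsequence converges to a stationary process with the stated covariance, and this has the form $(T_PY)$ for a wave $Y$ in some system. Let $\phi$ be a finite linear combination of functions $e(P(\xi))$. By Fatou's lemma, the bound \eqref{4.2} holds with $\phi Y$ in place of both waves. Hence the conditional expectation of $|\phi Y|^2$ on the invariant sets is the constant $\int|\phi|^2\rho$. By polarisation, almost every ergodic component has the same covariance.
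\end{proof}

\section{The symmetries of an extremal wave}
From here to the end of \S7 we suppose that Theorem \ref{theorem4.1} is false. Put
\[
\Lambda(Y)=e^{\|Y\|^2/4}\,\E\cos(\re Y)-1 .
\]
Then $\Lambda(Y)\ne0$ for some wave of bounded density in an ergodic system. We may therefore fix a sign, and positive numbers $M_0$ and $c_0$, so that $\pm\Lambda(Y)-c_0\|Y\|^2$ has positive supremum over all waves with $\rho_Y\le M_0$ in all ergodic systems. Take a maximising sequence whose densities converge weak-$*$. Lemmata \ref{lemma4.2} and \ref{lemma4.3} show that the supremum is attained. We call the waves attaining it \emph{extremal}. They are non-zero, and they form a closed set in each ergodic system.

\begin{lemma}\label{lemma5.1}
There is a number $\eta_0>0$ with the following property. In any ergodic system, a $\tau$-separated set of extremal waves lying within $2\eta_0$ of a given extremal wave has $O_\tau(1)$ elements.
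\end{lemma}

\begin{proof}
Regard $\cH$ as a real Hilbert space. Apart from a bounded form of rank at most $2$, the second derivative $\Lambda''(Y)$ is the quadratic form
\[
D\mapsto-e^{\|Y\|^2/4}\,\E\bigl[\cos(\re Y)\bigl((\re D)^2-\tfrac12\|D\|^2\bigr)\bigr].
\]
For an orthonormal basis $(D_i)$, Lemma \ref{lemma4.2} shows that the centred products $\re D_i\re D_j-\E[\re D_i\re D_j]$ $(i\le j)$ are orthogonal, with bounded norms. By Bessel's inequality, $\Lambda''(Y)$ has Hilbert--Schmidt norm $O(1)$ when $\rho_Y\le M_0$. By the $L^4$ bound it is also a Lipschitz function of $Y$ in the operator norm.

If $Y$ and $Y+D$ are distinct and extremal, then our functional cannot be strictly concave on the segment joining them. So $|\Lambda''[D,D]|\ge2c_0\|D\|^2$ at some point of this segment. When both ends lie within $2\eta_0$ of $Y_0$, and $\eta_0$ is small, it follows that $|\Lambda''(Y_0)[D,D]|\ge c_0\|D\|^2$. Let $\Pi$ be the projection to the eigenvectors of $\Lambda''(Y_0)$ with eigenvalues of modulus at least $c_0/2$. Then $\Pi$ has rank $O(1)$ and $\|\Pi D\|\gg\|D\|$, and the lemma follows.
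\end{proof}

We identify automorphisms of $(\Omega,\mu)$ with unitary operators. A \emph{self-joining} is an $A$-invariant measure $\lambda$ on $\Omega^2$ with both marginals $\mu$. It is the \emph{graph} of $g$ when $\int Y'(\omega')\overline{Y(\omega)}\d\lambda=\langle gY',Y\rangle$ for all $Y,Y'\in L^2(\mu)$.

\begin{lemma}\label{lemma5.2}
There exist an ergodic system generated by $\cH\ne0$, a Lie group $G$ of automorphisms containing the $T_P$ in its centre, and a finite tuple $\bfZ$ of $G$-smooth waves with bounded densities, with the following properties. The map $g\mapsto g\bfZ$ is an immersion. Also, for each neighbourhood of $1$ in $G$ there is a number $\eta_1>0$ such that every ergodic self-joining with
\begin{equation}\label{5.1}
\int|\bfZ(\omega)-\bfZ(\omega')|^2\d\lambda\le\eta_1^2
\end{equation}
is the graph of an element of this neighbourhood.
\end{lemma}

\begin{proof}
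Call an extremal wave $Y$ \emph{saturated} if no ergodic extension contains a new extremal wave at distance less than $\eta_0$ from $Y$. For $n=1,2,\ldots$ in turn, pass to an ergodic extension which maximises the size of a $(1/n)$-separated set of extremal waves in this ball. This is possible by Lemma \ref{lemma5.1}, and in the inverse limit $Y$ is saturated. By treating a countable dense set, we can saturate all the extremal waves of a given system in one ergodic extension. Repeat this process countably often.

Fix an extremal wave $Y_0$ of the initial system. In the final system, let $\cY_n$ be the set of extremal waves joined to $Y_0$ by a chain of $n$ steps through extremal waves, each step having length less than $\eta_0$. By induction, $\cY_n$ is totally bounded and its members are saturated. The union $\cY$ of these sets is closed, and it is $A$-invariant because $A$ is connected. Pass to the factor generated by $\cY$.

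Let $G_1$ be the group of automorphisms that commute with $A$ and preserve $\cY$, with the strong operator topology. This is the topology of pointwise convergence on $\cY$. If $\|gY_0-Y_0\|<\eta_0$, then $g^{\pm1}\cY_n\subseteq\cY_{n+1}$ for every $n$. Such $g$ form a relatively compact set, and so $G_1$ is locally compact. Now consider an ergodic self-joining in which the two copies of $Y_0$ are at distance less than $\eta_0$. By saturation the two copies of $\cY$ coincide, so the joining is the graph of an element of $G_1$.

By the Gleason--Yamabe theorem \cite[Theorem 1.1.13]{Tao2014}, there is an open subgroup $G_2$ of $G_1$ having arbitrarily small compact normal subgroups $K$ for which $G_2/K$ is a Lie group. Choose a tuple $\bfY$ from $\cY$ containing $Y_0$, and a positive $\tau<\frac13\min\{\eta_0,\|Y_0\|\}$, so that $\|g\bfY-\bfY\|\le3\tau$ implies $g\in G_2$. For small $K$, average $g\bfY$ against a smooth probability density on $G_2/K$ supported near $1$. This gives a smooth $K$-invariant tuple $\bfZ$ with bounded densities and $\|\bfZ-\bfY\|\le\tau$.

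Pass to the factor generated by $G_2\bfZ$, and let $G$ be the quotient of $G_2/K$ acting faithfully on it. An ergodic self-joining satisfying \eqref{5.1} with $\eta_1=\tau$ lifts to an ergodic self-joining of the previous system, in which the two copies of $\bfY$ are within $3\tau$. It is therefore the graph of an element of a fixed compact subset of $G$. Finally, adjoin finitely many translates $g\bfZ$ to $\bfZ$, so that the orbit map is an immersion and no element of this compact set other than $1$ fixes $\bfZ$. The last assertion then follows by compactness.
\end{proof}

We identify the Lie algebra $\grg$ of $G$ with a space of symmetric operators $W$ on the smooth vectors of $\cH$, the one-parameter groups being $e(tW)$. The bracket is $i[W,W']$, and $A$ is central in $\grg$. Put
\[
\grt_j=\{W:\xi^iW\in\grg\ \text{for}\ 0\le i\le j\}.
\]
Since $\xi$ has no eigenvalues, one has $\grt_j=0$ for $j\ge\dim\grg$. Let $b\ge3$ be the largest index with $\grt_b\ne0$, and let $U$ be the span of the spaces $\xi^i\grt_b$ $(0\le i\le b)$. Then $U$ is invariant under conjugation by $G$. It is abelian, because $i[\grt_b,\grt_b]\subseteq\grt_{2b}=0$. Let $\cH_0$ be the space of waves fixed by $e(U)$, let $\cH_1$ be its orthogonal complement in $\cH$, and let $\grn\supseteq U$ be the ideal of elements of $\grg$ vanishing on $\cH_0$.

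Consider an abelian subspace $V$ of $\grg$ containing $A+U$, with basis $\bfx=(x_1,\ldots,x_n)$. Put $V_1=V\cap\grn$, and let $\grc$ be the centraliser of $V$ in $\grn$. Let $\sigma$ be a finite measure on $V^*$ of maximal spectral type for the action of $V$ on $\cH_1$, and let $\cI$ be the ideal of real polynomials that vanish $\sigma$-almost everywhere. For $\chi\in V^*$, define the tangent space
\[
\Theta_\chi=\{w\in V^*:{\rm d}p(\chi)w=0\ \text{for all}\ p\in\cI\}.
\]
A \emph{derivation} is a linear map $\delta:V\to\grc$ with $\sum_i(\partial_ip)(\bfx)\,\delta x_i=0$ for all $p\in\cI$. Thus every polynomial identity among elements of $V$ may be differentiated by Leibniz's rule. A \emph{biderivation} is a bilinear map $V\times V\to\grc$ that is a derivation in each variable. We call $V$ \emph{admissible} when the following hold.
\begin{enumerate}
\item[(a)] Every biderivation is zero.
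\item[(b)] Given $w\in V_1^*$, for almost all $\chi$ no non-zero element of $\Theta_\chi$ restricts to $w$.
\item[(c)] Every finite measure on $G$ invariant under conjugation by $e(V)$ is carried by the centraliser of $e(V)$.
\end{enumerate}

We note two consequences. If $\delta$ and $\delta'$ are derivations, then $i[\delta x,\delta'y]$ is a biderivation, so by (a) the values of derivations commute. Next, we have:
\begin{enumerate}
\item[(d)] If $\delta$ is a derivation and $\delta x$ has pure point spectrum for all $x\in V_1$, then $\delta=0$.
\end{enumerate}
Indeed, almost every point of the joint spectrum of $V$ and $\delta V$ on $\cH_1$ is a pair $(\chi,w)$ with $w\in\Theta_\chi$, and the restriction of $w$ to $V_1$ lies in a countable set. Thus $w=0$ by (b).

\begin{lemma}\label{lemma5.3}
There is an admissible space $V$ all of whose derivations take values in $V_1$.
\end{lemma}

\begin{proof}
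We show first that $A+U$ is admissible. Let $\Gamma$ be a biderivation, and put $W=\Gamma(\xi,\xi)$. Since $\Gamma(\xi^i,\xi^j)=ij\xi^{i+j-2}W$ for $1\le i,j\le3$, we have $W\in\grt_4$. This is where the cubic term is used. For $E,E'\in\grt_b$ and $0\le i,j\le b-2$, Leibniz's rule gives
\[
\Gamma(\xi^{i+2}E,\xi^jE')-2\Gamma(\xi^{i+1}E,\xi^{j+1}E')+\Gamma(\xi^iE,\xi^{j+2}E')=-2\xi^{i+j}EE'W,
\]
so that $EE'W\in\grt_{2b-4}$. If $b=3$, then $W\in\grt_4=0$. If $b\ge5$, then $E^2W=0$ for all $E\in\grt_b$, and $W=0$ because $W\in\grn$. If $b=4$, then all odd powers of $W$ lie in $\grt_4$. So $W$ has finite spectrum, and $E=\operatorname{sgn}W$ lies in $\grt_4$. Derivations annihilate $E$, as $E^3=E$. Hence $\Gamma(\xi^iE,\xi^jE)=ij\xi^{i+j-2}W$ for $1\le i,j\le4$, and $W\in\grt_6=0$. Thus $W=0$ in every case. Leibniz's rule now places $\Gamma(\xi,E)$ and $\Gamma(E,\xi)$ in $\grt_{b+2}=0$, and then places $\Gamma(E,E')$ in $\grt_{2b}=0$. This proves (a).

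For (b), suppose that $\widetilde w\in\Theta_\chi$ restricts to $w$. For almost all $\chi$, some basis element $E$ of $\grt_b$ has $\chi(E)\ne0$. Write $t=\chi(\xi)$. The identity $E\cdot\xi^2E=(\xi E)^2$ gives $w(E)t^2-2w(\xi E)t+w(\xi^2E)=0$. The law of $t$ has no atoms, so outside a null set this forces $w(E)=w(\xi E)=0$. The identity $\xi\cdot E=\xi E$ then gives $\widetilde w(\xi)=0$. It follows that $w(\xi E')=tw(E')$ for all $E'\in\grt_b$, so that outside a null set $w(E')=0$. Hence $\widetilde w=0$.

For (c), let $E\in\grt_b$ and put $E'=E-gEg^{-1}$. Then $e(tE)ge(-tE)g^{-1}=e(tE')$. By Poincar\'e recurrence, for almost all $g$ this tends to $1$ along some sequence $t\to\infty$. So the group $e(\R E')$ is relatively compact, and $E'$ has pure point spectrum. The same holds for $\xi E'$. Since $\xi$ has no eigenvalues, we have $E'=0$, as required.

It now suffices to show that $V'=V+\delta V$ is admissible whenever $V$ is admissible and $\delta$ is a derivation, for we may then take $V$ of maximal dimension. We have seen that $V'$ is abelian. For $p\in\cI$, the relation $\sum_i(\partial_ip)(\bfx)\,\delta x_i=0$ is a polynomial identity in $V'$. Differentiating it, we find that if a derivation or tangent vector $\partial$ of $V'$ vanishes on $V$, then $\partial\circ\delta$ is a derivation or tangent vector of $V$. Applying (a) for $V$ repeatedly, a biderivation of $V'$ vanishes on $V\times V$, then on $V'\times V$ and $V\times V'$, and then everywhere. In the same way, since $\delta V\subseteq V'\cap\grn$, two applications of (b) for $V$ give (b) for $V'$.

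For (c), almost every $g$ commutes with $V$, and then $\delta'=\delta-g\delta g^{-1}$ is a derivation. Since the values of derivations commute, one has $e(t\delta x)ge(-t\delta x)g^{-1}=e(t\delta'x)$. Recurrence and (d) show that $\delta'=0$.
\end{proof}

Fix this space $V$, identify $V$ and $V^*$ with $\R^n$, and write $T_z=e(z)$ for $z\in V$. Let $H$ be the closed group of all $L\in{\rm GL}(V)$ that preserve $\cI$ and satisfy $(L-1)V\subseteq V_1$. Its Lie algebra is the space of derivations. Fix generators $p_1,\ldots,p_l$ of $\cI$. For each finite measure $\nu$ absolutely continuous with respect to $\sigma$, one has
\begin{equation}\label{5.2}
\lim_{\tau\to0}\ \sup_{|w|=1}\nu\{\chi:|{\rm d}p_i(\chi)w|\le\tau(1+|{\rm d}p_i(\chi)|)\ \text{for all}\ i\}=0 .
\end{equation}
For otherwise, on passing to a limit of the unit vectors, we would find $w\ne0$ lying in $\Theta_\chi$ for a set of $\chi$ of positive measure, contrary to (b). We also fix $\eta_1$ corresponding to a small relatively compact neighbourhood in Lemma \ref{lemma5.2}. Implicit constants may now depend on all these data.

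\section{The drift of neighbouring orbits}
Choose a countable dense set $\mathcal D$ of vectors in $\cH_1$ with compact $V$-spectrum, closed under the operators $x_i$ and under restriction to dyadic cubes of $V^*$. Adjoin a countable dense set of smooth vectors of $\cH_0$, and the components of $\bfZ$ and $W\bfZ$, for $W$ in a basis of $\grg$. The sample paths of these waves realise $\Omega$ as a Polish space on which $V$ acts continuously, and on which these waves are continuous.

By the ergodic theorem and Egorov's theorem, there is a compact set $\Omega^*$ of measure exceeding $1/2$ on which
\begin{equation}\label{6.1}
R^{-n}\int_V\varphi(z/R)\phi(T_z\omega)\d z\to\int\varphi\int\phi\d\mu\quad(R\to\infty)
\end{equation}
uniformly. Here $\varphi$ is any Schwartz function or indicator function of a ball, and $\phi$ is any member of a fixed countable subset of $L^1(\mu)$. We include in this subset a family determining weak convergence, all products of at most four of the above waves and their conjugates, and the functions $\mathcal M^2$ and $1_{\Omega^\flat}$. The set $\Omega^\flat$ is defined in \S7, and
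\[
\mathcal M(\omega)=\sup_{|z|\le1}|\nabla_z\bfZ(T_z\omega)|,
\]
which lies in $L^2(\mu)$ by Sobolev's inequality. We may assume that the almost sure properties of sample paths used below hold on all of $\Omega^*$.

A \emph{frame} is a map $z\mapsto T_{Lz}\omega$ with $\omega\in\Omega^*$ and $L\in H$. Two frames $(\omega,L)$ and $(\omega',L')$ are \emph{related} if $\omega'=T_y\omega$ for some $y\in V_1$. Write $\cB_r$ for the ball $|z|\le r$ in $V$, and define the distance $d_r$ between two frames by
\[
d_r^2=\avg_{z\in\cB_r}|\bfZ(T_{Lz}\omega)-\bfZ(T_{L'z}\omega')|^2 .
\]
Take a sequence of pairs of related frames with $L,L'\to1$, and scales $R\to\infty$. Push Lebesgue measure on $V$ forward by $x\mapsto(x,T_{RLx}\omega,T_{RL'x}\omega')$. By \eqref{6.1}, a subsequence converges to a measure ${\rm d}x\d\lambda_x$, in which almost every $\lambda_x$ is a $V$-invariant self-joining. Since fourth moments are bounded, this convergence extends to products of two of our waves. We call $(\lambda_x)$ a \emph{limit family}, and define operators $C_x$ on $\cH$ and an energy $\cE(x)$ by
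\[
\langle C_xY',Y\rangle=\int Y'(\omega')\overline{Y(\omega)}\d\lambda_x,\qquad\cE(x)=\int|\bfZ(\omega)-\bfZ(\omega')|^2\d\lambda_x .
\]
The contraction $C_x$ commutes with $e(V)$. It is the identity on $\cH_0$, because the two points differ by a translation in $V_1$.

\begin{lemma}\label{lemma6.1}
Every limit family has the following properties.
\begin{enumerate}
\item[(i)] For $Y,Y'\in\cH_1$, let $c(x,\chi)$ be the density with respect to $\sigma$ of the measure $S\mapsto\langle C_x1_S(\bfx)Y',Y\rangle$. For almost all $\chi$, the function $c(\cdot,\chi)$ is invariant under translation by $\Theta_\chi^\perp$.
\item[(ii)] For almost all $x$ with $\cE(x)\le\eta_1^2$, the joining $\lambda_x$ is the graph of $e(v(x))$, where $v(x)\in\grc$ and $|v(x)|^2\asymp\cE(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y,Y'\in\mathcal D$, and put $u(z)=Y(T_{Lz}\omega)$ and $u'(z)=Y'(T_{L'z}\omega')$. Since $H$ preserves $\cI$, both functions are annihilated by $p(\nabla/2\pi i)$ for $p\in\cI$. Write $p(\chi')-p(\chi)=\sum_i(\chi_i'-\chi_i)q_i(\chi,\chi')$, so that $q_i(\chi,\chi)=\partial_ip(\chi)$. The bilinear differential expressions in $\overline u$ and $u'$ with symbols $q_i$ then form a divergence-free vector field. Rescaling and passing to the limit gives
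\[
\sum_i\partial_i\langle C_x(\partial_ip)(\bfx)Y',Y\rangle=0
\]
as distributions in $x$. Apply this to the restrictions of $Y'$ to dyadic cubes. This proves (i) for $Y,Y'\in\mathcal D$, and the general case follows by density.

We next show that, for almost all $x$, almost all $V$-ergodic components of $\lambda_x$ define the same operator $C_x$. It suffices to test on $Y,Y'\in\mathcal D$. Let $\nu$ and $\nu'$ be their spectral measures. Fix a positive Schwartz function $\varphi$ with Fourier support in the unit ball, and put $h(z)=\varphi(z/R)\overline{u(z)}u'(z)$. We claim that
\begin{equation}\label{6.2}
\lim_{\tau\to0}\ \limsup_{R\to\infty}R^{-n}\int_{1/(\tau R)\le|w|\le\tau}|\widehat h(w)|^2\d w=0 .
\end{equation}
Divide $V^*$ into dyadic cubes $\theta$ of side about $\tau$. In the range of integration one has $\widehat h=\sum_\theta\widehat h_\theta$, where $h_\theta$ is formed from the restrictions of $Y$ to $\theta$, and of $Y'$ to a union $\theta^*$ of $O(1)$ nearby cubes. By \eqref{6.1} and Lemma \ref{lemma4.2}, one has $\limsup R^{-n}\|h_\theta\|_2^2\ll\nu(\theta)\nu'(\theta^*)$. A point $w$ in the support of $\widehat h_\theta$ lies within $1/R$ of the difference of two zeros of $\cI$, both within $O(\tau)$ of $\theta$. For $|w|\ge1/(\tau R)$ it follows that $|{\rm d}p_i(\chi)w|\ll\tau|w|$ for all $\chi\in\theta$. By \eqref{5.2}, the cubes contributing at a given $w$ have total $\nu$-measure $o(1)$ as $\tau\to0$. Cauchy's inequality with weights $\nu(\theta)$ now gives \eqref{6.2}.

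Let $h_r$ be the average of $h$ over translations by $\cB_r$. By lower semicontinuity, $\liminf R^{-n}\|h_r\|_2^2$ is at least
\begin{equation}\label{6.3}
\int\varphi(x)^2\bigl\|\E_{\lambda_x}[\overline Y\otimes Y'\mid\text{$V$-invariant sets}]\bigr\|_2^2\d x .
\end{equation}
In this squared norm of $h_r$, the frequencies $|w|\ge\tau$ contribute $o(1)$ as $r\to\infty$. Those with $|w|\le1/(\tau R)$ contribute at most $\int\varphi(x)^2|\langle C_xY',Y\rangle|^2\d x$ in the limit, since $h(Rx)$ converges weakly to $\varphi(x)\langle C_xY',Y\rangle$. In view of \eqref{6.2}, the last integral is an upper bound for \eqref{6.3}. So the conditional expectation in \eqref{6.3} has variance zero, as required.

Now suppose that $\cE(x)\le\eta_1^2$. Almost every $V$-ergodic component $\lambda'$ of $\lambda_x$ has energy $\cE(x)$. By Lemma \ref{lemma5.2}, a positive proportion of the $A$-ergodic components of $\lambda'$ are graphs of elements of $G$. The graph components define a finite measure on $G$ invariant under conjugation by $e(V)$. By (c) they are $V$-invariant, so $\lambda'$ is itself the graph of an element $g$ near $1$ that commutes with $e(V)$. This element acts on $\cH$ as $C_x$, so it is independent of $\lambda'$ and trivial on $\cH_0$. Since the orbit map of $\bfZ$ is an immersion, (ii) follows.
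\end{proof}

\begin{lemma}\label{lemma6.2}
Take a sequence of limit families with $\avg_{\cB_1}\cE\le\eta^2$, where $\eta\to0$. Redefine $v(x)$ to be $0$ where $\cE(x)>\eta$. Along a subsequence, the functions $\eta^{-2}\cE$ are locally uniformly integrable, and $\eta^{-1}v(x)\to v_0+\delta x$ in $L^2_{\rm loc}(V)$. Here $v_0\in\grc$, the map $\delta$ is a derivation, and both have norm $O(1)$.
\end{lemma}

\begin{proof}
Decompose the energy spectrally as $\cE(x)=\int\cE(x,\chi)\d\sigma(\chi)$. By Lemma \ref{lemma6.1}(i), the function $\cE(\cdot,\chi)\ge0$ is invariant under $\Theta_\chi^\perp$. Let $\rho$ be a large multiple of the sum of the densities, with respect to $\sigma$, of the $\cH_1$-components of $\bfZ$ and $W\bfZ$, for $W$ in a basis of $\grg$. Then
\begin{equation}\label{6.4}
\cE(x,\chi)\le\rho(\chi)\cE(x).
\end{equation}
This is trivial when $\cE(x)>\eta_1^2$, and follows from Lemma \ref{lemma6.1}(ii) otherwise.

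By \eqref{5.2}, there is a number $\tau>0$ such that, for every $x\ne0$, the set of $\chi$ with $\operatorname{dist}(x,\Theta_\chi)\le\tau|x|$ has $\rho\sigma$-measure at most $1/2$. By \eqref{6.4}, the other values of $\chi$ carry at least half of $\cE(x)$. For these, the affine space $x+\Theta_\chi^\perp$ passes within $(1-\tau^2/2)|x|$ of the origin. Integrating along such affine spaces, we find that the integral of $\cE$ over $\cB_{(1+\tau^2/4)r}$ is $O(\int_{\cB_r}\cE)$. Hence
\begin{equation}\label{6.5}
\int_{\cB_r}\cE(x)\d x\ll r^{O(1)}\eta^2\quad(r\ge1).
\end{equation}

Consider the finitely many functions $a(x)=\eta^{-1}\langle(C_x-1)\bfZ,\bfY\rangle$, where $\bfY$ is $\bfZ$ or one of the $W\bfZ$. Each has the form $\int a(x,\chi)\d\sigma(\chi)$, where $a(\cdot,\chi)$ is invariant under $\Theta_\chi^\perp$ and $|a(x,\chi)|\le\rho(\chi)\eta^{-1}\cE(x)^{1/2}$. With $\varphi$ as before, the Fourier transform of $\varphi a(\cdot,\chi)$ is supported within $1$ of $\Theta_\chi$. By Cauchy's inequality, \eqref{5.2} and \eqref{6.5}, the integral of $|\widehat{\varphi a}(w)|^2$ over $|w|\ge M$ tends to $0$ as $M\to\infty$, uniformly along our sequence. So the functions $a$ are precompact in $L^2_{\rm loc}(V)$.

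Where $\cE(x)\le\eta_1^2$, the vector of values $a(x)$ is an injective linear function of $\eta^{-1}v(x)$, with a relative error $O(|v(x)|)$. Here we use the original definition of $v$. Elsewhere, the choice $\bfY=\bfZ$ gives $|a(x)|\ge\cE(x)/(2\eta)$. Thus $\eta^{-2}\cE\ll\sum|a|^2$ everywhere, and this proves uniform integrability. Locally, the set where $\cE>\eta$ has measure $O(\eta)$. Hence, along a subsequence, $\eta^{-1}v$ converges in $L^2_{\rm loc}(V)$ to a function $v_\infty:V\to\grc$.

For every smooth wave $Y$, it follows that $\eta^{-1}(C_x-1)Y\to2\pi iv_\infty(x)Y$ in $L^2_{\rm loc}$. Lemma \ref{lemma6.1}(i) therefore gives $\sum_i(\partial_ip)(\bfx)\,\partial_iv_\infty=0$ for all $p\in\cI$. After mollification, the first derivative of $v_\infty$ at each point is a derivation, and the second derivative is a biderivation. By (a), the function $v_\infty$ is affine. Its coefficients are $O(1)$, since its norm in $L^2(\cB_1)$ is $O(1)$.
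\end{proof}

An affine drift can be removed by adjusting one of the frames.

\begin{lemma}\label{lemma6.3}
Let $M\ge2$, let $\eta$ be sufficiently small in terms of $M$, and let $R_0$ be sufficiently large in terms of both. Suppose that $R\ge R_0$, and that $(\omega,L)$ and $(\omega',L')$ are related frames with $|L-1|,|L'-1|\le1/R_0$ and $d_R\le\eta$. Then there exist $L''\in H$ and $v_0\in\grc$ with $|L''-L'|\ll\eta/R$ and $|v_0|\ll1$, such that
\[
\avg_{z\in\cB_r}|\bfZ(T_{L''z}\omega')-(\bfZ+2\pi i\eta v_0\bfZ)(T_{Lz}\omega)|^2\le(\eta/4)^2\quad(R\le r\le MR).
\]
The implicit constants do not depend on $M$ or $\eta$.
\end{lemma}

\begin{proof}
Otherwise, for each $\eta$ in a sequence tending to $0$ there are counterexamples with $R_0\to\infty$, and these define a limit family. Take $v_0$ and $\delta$ from Lemma \ref{lemma6.2}, and put $L''=L'\exp(-\eta\delta/R)$. This lies in $H$ by Lemma \ref{lemma5.3}. For fixed $\eta$, the mean value in the lemma with $r=MR$ tends to
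\[
\avg_{x\in\cB_M}\int|(T_{-\eta\delta x}\bfZ)(\omega')-(\bfZ+2\pi i\eta v_0\bfZ)(\omega)|^2\d\lambda_x .
\]
The inner integral is $O_M(|v(x)-\eta v_0-\eta\delta x|^2+\eta^4)$ where $\cE(x)\le\eta$, and $O_M(\cE(x))$ elsewhere. By Lemma \ref{lemma6.2} the mean value is $o(\eta^2)$. Passing to a radius $r\ge R$ costs a factor at most $M^n$, and we have a contradiction.
\end{proof}

\section{The proof of Theorem \ref{theorem4.1}}
The closure of $e(V)$ in $G$ is the product of a vector group $\R^a$ and a torus. Let $\varpi:V\to\R^a$ be the resulting linear map. By Lemma \ref{lemma5.2}, one has $\|T_y\bfZ-\bfZ\|>\eta_1$ whenever $|\varpi y|$ is large. The elements of $\ker\varpi$ have pure point spectrum. Hence $\varpi V_1\ne0$, as one sees by considering $E$ and $\xi E$ with $0\ne E\in\grt_b$. By (d), moreover,
\begin{equation}\label{7.1}
\bigl\|\varpi(L-1)|_{V_1}\bigr\|\gg|L-1|\quad\text{for $L\in H$ near $1$}.
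\end{equation}

Let $\kappa>0$ be a small constant. By \eqref{4.2} and Chebyshev's inequality, there is a set $\Omega^\flat$ of measure at least $1/2$ on which
\begin{equation}\label{7.2}
\ell^{-1}\sum_{t=1}^\ell|\bfZ(T_{t\xi+d}\omega)-\bfZ(T_{t\xi}\omega)|^2\ge\|T_d\bfZ-\bfZ\|^2-\eta_1^2/2
\end{equation}
for all powers of two $\ell\ge\ell_0$ and all $d\in\kappa\Z^n$ with $|d|^{2n}\le\ell$. Indeed, the probability of failure for a given $\ell$ is $O_\kappa(\ell^{-1/2})$. We first show that no map close to a long translation can nearly preserve a sample path.

\begin{lemma}\label{lemma7.1}
Let $F(z)=\bfZ(T_z\omega)$ with $\omega\in\Omega^*$, and let $\beta(z)=Lz+y$. Suppose that $|y|\to\infty$, and that
\[
|\varpi y|\gg|y|,\quad|L-1|\le|y|^{-2n-1},\quad r\ge|y|^{2n+1},\quad|L-1|r=o(|y|).
\]
Then $\avg_{\cB_{2r}}|F\circ\beta-F|^2\gg\eta_1^2$.
\end{lemma}

\begin{proof}
Let $\ell$ be the least power of two exceeding $(2|y|)^{2n}$. For $z\in\cB_r$, let $d$ be a point of $\kappa\Z^n$ nearest to $\beta(z)-z$, so that $d=y+o(|y|)$. By \eqref{6.1}, one has $T_z\omega\in\Omega^\flat$ for at least a third of $\cB_r$. For these $z$, the bound \eqref{7.2} shows that the mean of $|F(z+t\xi+d)-F(z+t\xi)|^2$ over $1\le t\le\ell$ is at least $\eta_1^2/2$.

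Since $|L-1|\ell=o(1)$, the point $z'=\beta(z+t\xi)$ lies within $O(\kappa)$ of $z+t\xi+d$. Replacing the latter by $z'$ changes the value of $F$ by $O(\kappa\mathcal M(T_{z'}\omega))$, and by \eqref{6.1} this error has mean square $O(\kappa^2)$. The lemma follows on averaging over $z$, provided that $\kappa$ is small in terms of $\eta_1$ and $\|\mathcal M\|_2$.
\end{proof}

We now construct such a map. Choose in turn a small number $c>0$, a large number $M$, a small number $\eta$, and $R_0$ as in Lemma \ref{lemma6.3}. Let $K$ be an integer that is large in terms of $n$, and let $N\to\infty$ through powers of $K$. Fix a lattice cube of side $N$ in $V_1$. By averaging, there is a point $\omega$ such that $T_y\omega\in\Omega^*$ for at least half of the lattice points $y$ in this cube. To each such $y$ attach a frame $(T_y\omega,L_y)$, initially with $L_y=1$.

By compactness of $\Omega^*$, these frames fall into a number of classes independent of $N$, each of $d_{R_0}$-diameter at most $\eta$. Given a class of $d_R$-diameter at most $\eta$, fix one member, and adjust all the frames by Lemma \ref{lemma6.3}. Then divide the class according to the approximate value of $v_0$. We obtain $O(1)$ classes, the bound being independent of $M$, each of $d_r$-diameter at most $\eta$ for $R\le r\le MR$.

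Repeat this for $R=R_0,MR_0,M^2R_0,\ldots$, up to $N$. The adjustments made at scales $R$ and above total $O(\eta/R)$. So the hypothesis $|L_y-1|\le1/R_0$ persists, and, by \eqref{6.1} applied to $\mathcal M^2$, these adjustments alter $d_r$ by $O(\eta)$ for $R_0\le r\le R$. When $M$ is large in terms of $c$, we finish with $O(N^c)$ classes. Subdivide according to the value of $L_y$. We find a set $S$ of lattice points, of density $\gg N^{-(n^2+1)c}$ in the cube, whose frames satisfy
\begin{equation}\label{7.3}
|L_y-L_{y'}|\le N^{-c}\quad\text{and}\quad d_r\ll\eta\quad(y,y'\in S,\ R_0\le r\le N).
\end{equation}

Call a scale $r=K^j\le N$ \emph{good} for $y\in S$ if all the children of the $K$-adic cube of side $r$ containing $y$ meet $S$. If every point of $S$ had at least $J$ bad scales, then $S$ would have density at most $(1-K^{-n})^J$. So some $y_*\in S$ has only $O(c\log N)$ bad scales. At a good scale $r$ for $y_*$, and for any linear map $\Gamma$ on $V_1$, there is a point $y\in S$ with
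\begin{equation}\label{7.4}
|y-y_*|\ll r\quad\text{and}\quad|\Gamma(y-y_*)|\gg\|\Gamma\|r .
\end{equation}
Put $F(z)=\bfZ(T_{z+y_*}\omega)$ and $\beta_y(z)=L_yL_{y_*}^{-1}z+y-y_*$. Suppose that $R_0\le r\le N^{1/2}$, and that $\beta$ is a word of bounded length in maps $\beta_y^{\pm1}$ with $y\in S$ and $|y-y_*|\ll r$. Then \eqref{7.3} and the triangle inequality give
\begin{equation}\label{7.5}
\avg_{\cB_{2r}}|F\circ\beta-F|^2\ll\eta^2 .
\end{equation}

We define words $\gamma_j(z)=L_jz+y_j$, and write $\lambda_j=|L_j-1|$. Use \eqref{7.4} with $\Gamma=\varpi$, at the first good scale above $N^c$, to choose $\gamma_0=\beta_y$ with $|\varpi y_0|\asymp|y_0|\gg N^c$. Given $\gamma_j$, stop if $\lambda_j\le|y_j|^{-2n-1}$. Otherwise, let $r_j$ be the first good scale above $|y_j|/\lambda_j$. By \eqref{7.1} and \eqref{7.4}, one of the maps $\beta_y$, say $\beta'(z)=L'z+y'$, satisfies $|y'|\ll r_j$ and $|\varpi(L_j-1)y'|\gg\lambda_jr_j$. Put $\gamma_{j+1}=(\beta'\gamma_j)^{-1}\gamma_j\beta'$. Then
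\[
y_{j+1}=(L'L_j)^{-1}\bigl((L_j-1)y'-(L'-1)y_j\bigr).
\]
Since $|L'-1|\ll N^{-c}$, we obtain
\[
\lambda_{j+1}\ll N^{-c}\lambda_j\quad\text{and}\quad|\varpi y_{j+1}|\asymp|y_{j+1}|\asymp\lambda_jr_j\ge|y_j| .
\]

The ratio $|y_{j+1}|/|y_j|$ is $O(K^m)$, where $m$ is the number of bad scales passed over in choosing $r_j$. No bad scale is passed over twice, because $|y_{j+1}|/\lambda_{j+1}\gg N^cr_j$. Hence $N^c\ll_j|y_j|\ll_jN^{Cc}$, with $C$ depending only on $n$, while $\lambda_j\ll_jN^{-(j+1)c}$. The process therefore stops after a number of steps bounded in terms of $n$. All the scales used are $N^{O(c)}$, and so are smaller than $N^{1/2}$ when $c$ is small.

Let $\gamma_j$ be the last word, and put $r=\max\{r_{j-1},|y_j|^{2n+1}\}$, omitting $r_{j-1}$ if $j=0$. Then $\lambda_jr\ll1+N^{-c}|y_j|$, so Lemma \ref{lemma7.1} applies to $\gamma_j$. It contradicts \eqref{7.5} when $\eta$ is small. This completes the proof of Theorem \ref{theorem4.1}.

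\section{The minor arcs}
We return to the notation of \S\S1 to 3, and put $Q=X^{1/20}$.

\begin{lemma}\label{lemma8.1}
Suppose that $h_1=0$ and $h_2\ne0$, and let $w$ be a fixed smooth weight. Then, uniformly in $\bfh$ and in intervals $I$ satisfying all the hypotheses of Lemma \ref{lemma3.3}, including \eqref{3.5}, one has
\[
\int_I|\Phi_5(\alp_3;w)|\d\alp_3=o(\delta X^5).
\]
\end{lemma}

\begin{proof}
Take any sequence of such data with $X\to\infty$. Choose $(\alp_0,\bfalp)$ uniformly from $[0,1)\times D$, and for $P\in A$ put
\[
F_X(P)=X^{-1/2}\sum_xw(x/X)e(\alp_0+\psi(x;\bfalp)+P(x/X)).
\]
Translation by a fixed polynomial moves $\alp_3$ by $O(X^{-3})=o(\delta)$, so these random functions are asymptotically stationary. The equations $x_1^j+x_2^j=y_1^j+y_2^j$ $(j=1,2)$ have only diagonal solutions. Hence the moments of orders $2$ and $4$ converge as required in Lemma \ref{lemma4.3}, with $\rho=|w|^2$. By that lemma and Theorem \ref{theorem4.1}, the functions $F_X$ converge in finite-dimensional law to the corresponding Gaussian process $F$. By \eqref{3.6}, the variables $|F_X(t\xi)|^{10}$ are uniformly integrable.

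The factor $e(-\bfalp\cdot\bfh)$ is independent of $\alp_1$ and has mean zero in $\alp_2$. In the definition of $\Phi_5$, we may therefore average $|f_w|^{10}$ over translations of $\alp_1$, and subtract any constant. It follows that, for each $r$,
\[
\limsup_{X\to\infty}\frac1{\delta X^5}\int_I|\Phi_5(\alp_3;w)|\d\alp_3\le\E\Bigl|r^{-1}\sum_{t=1}^r|F(t\xi)|^{10}-\E|F(0)|^{10}\Bigr| .
\]
The correlations of the stationary Gaussian sequence $F(t\xi)$ tend to zero, so the right hand side tends to $0$ as $r\to\infty$.
\end{proof}

\begin{lemma}\label{lemma8.2}
Suppose that $h_1=0$ and $0<|h_2|\le X^{1/2}$, and let $w$ be a fixed smooth function supported in $[-2,2]$. Then, uniformly in $\bfh$, one has $\int_{\grm(Q)}|\Phi_5(\alp_3;w)|\d\alp_3=o(X^4)$.
\end{lemma}

\begin{proof}
Put $m=3|h_2|$ and $\eta=1/100$. We divide according to the size of $\|m\alp_3\|$. The range $\|m\alp_3\|>X^{-1+\eta}$ contributes $O(1)$, by Lemma \ref{lemma2.1} with $r$ large.

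Suppose next that $\|m\alp_3\|\le X^{-2-\eta}$. Such a point can lie on an arc of $\grM(X^{3/4})$ only when $q\mid m$. Also, one has $\Psi\le Q^{-1}$ on $\grm(Q)$. By \eqref{3.2}, this range contributes $O(X^{4-\eta+\eps}+X^{4+\eps}Q^{-1/3})$.

Divide the remaining range into dyadic pieces $\theta<\|m\alp_3\|\le2\theta$. Each piece consists of $2m$ intervals of length $\delta=\theta/m$, two for each reduced fraction $a/q$ with $q\mid m$. When $\theta\le X^{-1-\eta}$, the first estimate of Lemma \ref{lemma3.3} bounds the contribution of the piece by
\[
\ll X^{5+\eps}\bigl(\theta+X^{-1}m^{2/3}\theta^{1/3}+X^{-2}m^{1/3}\theta^{-1/3}+m^{2/3}\theta^{4/3}\bigr)\ll X^{4-\eta/3+\eps}.
\]

When $X^{-1-\eta}<\theta\le X^{-1+\eta}$, one has $\delta\gg X^{-3/2-\eta}$ and $\Delta\ll X^{4\eta/3}$, so \eqref{3.5} holds. By Lemma \ref{lemma8.1}, the piece contributes $o(\theta X^5)$, uniformly in $\theta$. By Lemma \ref{lemma2.1} with $r=2$, and the last estimate of Lemma \ref{lemma3.3}, its contribution is also $O(X^3/\theta)$. For any fixed $M$, use the first bound when $\theta\le M/X$, and the second otherwise. The total is $o(X^4)+O(X^4/M)$, and $M$ is arbitrary.
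\end{proof}

\begin{lemma}\label{lemma8.3}
When $s>11/2$ and $0<|h_1|\le sX$, one has
\[
\int_{\grm(Q)}|\Phi_s(\alp_3;1_{(0,1]})|\d\alp_3\ll X^{2s-6+\eps}Q^{-(2s-11)/3}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemma2.2}, the bound \eqref{3.1} and Schwarz's inequality, the integral is
\[
\ll X^{\eps-1}(XQ^{-1/3})^{2s-11}\Bigl(\int_0^1g^2U_5\d\alp_3\Bigr)^{1/2}\Bigl(\int_0^1U_6\d\alp_3\Bigr)^{1/2},
\]
the weight being $1_{(0,2]}$. Both integrals here are $O(X^{6+\eps})$, the first by Lemma \ref{lemma3.1}.
\end{proof}

\section{The major arcs, and the proof of Theorems \ref{theorem1.1} and \ref{theorem1.2}}
Put $I_w(\bfbet)=\int w(u)e(\psi(u;\bfbet))\d u$, and define $\grJ_s(\bfh;w)$ by \eqref{1.2} with $I_w$ in place of $I$.

\begin{lemma}\label{lemma9.1}
For real $s\ge5$ and any weight $w$, one has, uniformly in $\bfh$,
\[
\int_{\grM(Q)}\Phi_s(\alp_3;w)\d\alp_3=\grJ_s(\bfh;w)\grS_s(\bfh)X^{2s-6}+O(X^{2s-6-1/200}).
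\]
\end{lemma}

\begin{proof}
Put $Z=X^{1/10}$. The set $\grM(Q)$ has measure $O(Q^2X^{-3})$. By \eqref{3.1} and \eqref{3.2}, the points $\bfalp\notin\grK(Z)$ therefore contribute
\[
\ll X^{2s-6+\eps}Z^{-4/3}Q^2=X^{2s-6-1/30+\eps}.
\]
The set $\grK(Z)$ has measure $O(Z^4X^{-6})$. On it, \cite[Theorem 7.2]{Vau1997} and partial summation give
\[
f_w(\bfalp)=Xq^{-1}S(q,\bfa)I_w(\bfbet)+O(Z),\qquad\beta_j=X^j(\alp_j-a_j/q).
\]
Replacing $f_w$ by the main term here costs $O(Z^5X^{2s-7})$.

It remains to complete the sum over $q$ and the integral over $\bfbet$. In every term to be added, either $q>Q^{1/2}$ or $|\bfbet|>Q^{1/2}$. So $q^{-1}S(q,\bfa)I_w(\bfbet)\ll Q^{\eps-1/6}$, by \cite[Theorems 7.1 and 7.3]{Vau1997}. The series \eqref{1.3} converges absolutely for $s=9/2$. Also, partial integration gives $I_w(\bfbet)=-\int uI(u\beta_1,u^2\beta_2,u^3\beta_3)\d w(u)$, whence $\|I_w\|_9\ll\|I\|_9\ll1$. The completion therefore costs $O(X^{2s-6}Q^{\eps-1/6})$, and the lemma follows.
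\end{proof}

Theorem \ref{theorem1.2} is immediate from Lemmata \ref{lemma8.3} and \ref{lemma9.1}.

To prove Theorem \ref{theorem1.1}, let $\tau>0$ be small. Choose smooth weights with $0\le w_-\le1_{(0,1]}\le w_+$, of total variation $2$, which differ from $1_{(0,1]}$ only within $\tau$ of $0$ and $1$. The integral of $\Phi_5(\alp_3;w_\pm)$ over $[0,1)$ counts the solutions of \eqref{1.1} with non-negative weights, so $B_5(X;\bfh)$ lies between these two integrals. By Lemmata \ref{lemma8.2} and \ref{lemma9.1}, they equal
\[
\grJ_5(\bfh;w_\pm)\grS_5(\bfh)X^4+o(X^4).
\]
As $\tau\to0$, the functions $I_{w_\pm}$ converge uniformly to $I$ and remain bounded in $L^9(\R^3)$. They therefore converge in $L^{10}(\R^3)$, and so $\grJ_5(\bfh;w_\pm)\to\grJ_5(\bfh)$ uniformly in $\bfh$ and $X$. Since $\grS_5(\bfh)\ll1$, the asymptotic formula follows.

Finally, let $\bfh$ be fixed. Then $\grJ_5(\bfh)\to\|I\|_{10}^{10}>0$. The conditions $2\mid h_2$ and $6\mid h_3$ are necessary for solubility, because $2\mid x^2-x$ and $6\mid x^3-x$. Suppose that they hold. The pairs $(a,a+u+1)$ and $(a+1,a+u)$ have power sums differing by $(0,2u,3u(2a+u+1))$. Use one such choice with $a=0$ and $u=h_2/2-1$, and another with $u=1$ and a suitable value of $a$, and put $x_5=y_5$. This gives an integral solution of \eqref{1.1} with $s=5$. It has three distinct coordinates, and so is non-singular. Thus every $p$-adic factor of the absolutely convergent product $\grS_5(\bfh)$ is positive, and $\grS_5(\bfh)>0$. This completes the proof of Theorem \ref{theorem1.1}.

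\end{document}
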